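# Explicit Graphs That Look 3-Colorable to Ω(n) Rounds of Sum-of-Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ and every odd cycle, we construct in deterministic polynomial time bounded-degree $n$-vertex graphs with independence number at most $\varepsilon n$ that $\Omega(n)$ levels of Sum-of-Squares (SoS) cannot distinguish from graphs homomorphic to the cycle. This gives explicit linear-level integrality gaps of $3$ versus any constant for graph coloring, and of the optimal factor $2-\varepsilon$ for Vertex Cover. The linear-level gaps in the literature for these problems are weaker and rely on random instances.

The proof has two parts. We build an explicit layered game of linear size and arbitrarily small soundness on the product of a high dimensional expander with itself. We then give a new analysis of OpenAI's recent reduction for 3-colorable graphs, which works on this game and needs no parallel repetition.

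## 1 Introduction

Hopkins and Lin [HL22] used good quantum LDPC codes to construct explicit 3-XOR instances that are far from satisfiable and yet fool $\Omega(n)$ levels of SoS. They asked for explicit hard instances of classical graph problems, naming independent set and chromatic number. Simple gadgets applied to their instances keep a linear number of levels, but give only a small gap. Amplifying that gap by parallel repetition raises the instance size to a power, and the linear bound is lost.

For these problems even random instances leave a lot open. At a linear number of levels they give a gap of $7/6$ for Vertex Cover [Sch08], and of $\ell$ versus $2^{\Omega(\ell)}$ colors for large $\ell$ [Tul09]. We show that explicit graphs achieve every constant gap that is not ruled out by the easy algorithms for bipartiteness and for 2-approximating Vertex Cover.

**Theorem 1.1 (Main Result).** *For every $k\ge1$ and $\varepsilon>0$ there are $\mu>0$ and an infinite family of bounded-degree graphs, constructible in deterministic polynomial time, such that each graph $\Gamma$ in the family, on $n$ vertices, satisfies:*

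1. *Every independent set of $\Gamma$ has size at most $\varepsilon n$.*
2. *$\mu n$ levels of SoS cannot refute that $\Gamma$ has a homomorphism to the cycle $C_{2k+1}$.*

A linear number of levels is best possible, since level $n$ is exact. Odd cycles are also the strongest possible promise, since every non-bipartite graph contains one.

**Corollary 1.2.** *Each of the following gaps holds against $\Omega(n)$ levels of SoS on an explicit family, for every $\varepsilon>0$.*

1. *Coloring: graphs that look 3-colorable and have chromatic number at least $1/\varepsilon$.*
2. *Independent Set: $(1/2-\varepsilon)n$ versus $\varepsilon n$. Hence Vertex Cover has gaps arbitrarily close to $2$.*
3. *Vertex Cover in $\ell$-uniform hypergraphs, for any $\ell\geq 2$: $(1/\ell+\varepsilon)n$ versus $(1-\varepsilon)n$.*

### 1.1 Mixing Games

The proof goes through an object we call a *mixing game*. It consists of a system of linear constraints that looks satisfiable to SoS, together with correlated random questions $z_0,z_1,\dots,z_m$. Each question sees a bounded set of variables, and $z_1,\dots,z_m$ each see everything that $z_0$ sees. We require two properties.

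- **Soundness.** A local solution chosen with knowledge of $z_1,\dots,z_m$ almost never matches a guess made from $z_0$ alone.
- **Mixing.** Given the earlier questions, each of $z_1,\dots,z_m$ is nearly independent of the later ones.

**Theorem 1.3 (informal Theorem 5.5).** *There are explicit mixing games with any constant number of layers and arbitrarily small soundness and mixing errors that fool a number of SoS levels linear in their size.*

## 2 Proof Overview

### 2.1 From Games to Graphs

We use the graph construction of [OAI26a]. A vertex is a function $f$ from local solutions to the circle $\mathbb T=\mathbb R/\mathbb Z$, and $f$ is adjacent to $g$ when $g$ is uniformly close to $f+1/2$. Evaluating every function at the SoS pseudo-solution sends adjacent vertices to nearly antipodal points. This yields the apparent homomorphism to an odd cycle.

A random vertex is a sum of $m$ random tables, one per layer, each scaled by a coefficient. Each coefficient value is $R$ times less likely than the next smaller one.

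A large independent set gives a Lipschitz function on the vertices that notices rotation by $1/2$. Such a function singles out a bounded set of influential answers to $z_0$. Suppose we could attribute each influential answer to one layer, in a way that survives a small change of coefficients. Lowering that layer's coefficient would keep the answer influential and make the configuration $R$ times more likely. For large $R$ this contradicts the bound on the number of influential answers.

In [OAI26a] the attribution comes from conditioning on all but one of many independent Label Cover tests, followed by a Ramsey argument. That is unavailable in our game, where conditioning on even one question leaves an instance of constant size, which is satisfiable.

Instead we reveal the layers one at a time and track the conditional probability that a given answer is influential. We attribute the answer to the first layer at which this probability passes a random threshold. Soundness shows that the probability starts below the threshold. Mixing shows that a layer with coefficient zero is almost never chosen. A likelihood-ratio bound shows that the choice is stable.

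### 2.2 Constructing Mixing Games

We start with an affine Tanner system on the product of an expander with itself, modulo a free group action, as in the constructions of good quantum codes. Solutions on linear-size sets extend to larger sets, which gives the SoS lower bound. A rank argument shows that every assignment violates a constant fraction of the constraints. This fraction does not depend on the degree, so we may take the expander to be part of a high dimensional expander with arbitrarily good links. The questions are faces of the product of that complex with itself.

To make the soundness small, suppose a strategy wins with probability $\sigma$. We show that it determines a list of at most $4/\sigma$ values for each variable, and that these lists match up along almost every constraint. They need not split into global assignments. But the constraints are affine over $\mathbb F_p$, and we choose $p>4/\sigma$. Averaging each list in $\mathbb F_p$ then gives a single assignment that satisfies almost everything, a contradiction.

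## 3 Discussion

### 3.1 Related Work

**Hierarchy lower bounds.** Linear-level SoS bounds for random CSPs, and reductions from them, are due to Grigoriev, Schoenebeck and Tulsiani [Gri01, Sch08, Tul09]. Explicit instances of linear equations were given in [DFHT21, HL22, GK24]. For approximate coloring there are also lower bounds against hierarchies based on linear programming and affine integer relaxations [CŽ22, CGP25]. Erdős [Erd62] showed with random graphs that the chromatic number can be large while every small linear-size set is 3-colorable. The graphs of Theorem 1.1 share this property.

**Hardness of approximation.** Fei, Minzer and Wang [FMW26] proved that coloring 3-colorable graphs with any constant number of colors is NP-hard. OpenAI proved the independent-set version [OAI26a] and factor $2-\varepsilon$ hardness for Vertex Cover [OAI26b]. These reductions have polynomial blow-up, and a blow-up with exponent $C$ turns a linear-level bound into one for $n^{1/C}$ levels.

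Section 6 takes from [OAI26a] the circle-valued vertices, the geometric coefficients, the auxiliary random phases, the use of Austin's theorem, and the idea of lowering a coefficient. Its new ingredient is the martingale attribution.

**Codes and agreement tests.** Our linear system belongs to the family of product constructions in [BE21, PK22, DELLM22, LZ22, DHLV23]. The proof of Lemma 8.3 adapts their local-to-global argument. The link between product expansion and extending partial codewords appears in [KP25]. That small-soundness agreement tests lead to lists on a cover was shown in [DD24]. The constructions in [BLM24, DDL24] deal with this by choosing complexes without small covers, and [BMV25] uses such complexes to build quasi-linear PCPs. Our averaging step makes spectral expansion sufficient.

### 3.2 Further Directions

Our $\mu$ decays very quickly with $\varepsilon$, and we do not match Tulsiani's nearly linear gaps for independent set at a subpolynomial number of levels. We also leave open the question in [HL22] of explicit $k$-CSPs with soundness $2k/2^k+\varepsilon$. Finally, our argument uses a worst-case Lipschitz condition. Problems such as Max-Cut supply only an average-case one.

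## 4 Preliminaries I: From Games to Graphs

### 4.1 Sum-of-Squares

A *level-$t$ pseudo-distribution* on finite-valued variables gives a distribution on the assignments to each set of at most $2t$ variables. The marginals must be consistent, and $\tilde{\mathbb E}[P^2]\ge0$ must hold whenever $P$ is a sum of real functions of at most $t$ variables each. We say that $t$ levels of SoS *cannot refute* a CSP if, under some level-$t$ pseudo-distribution, every constraint holds with probability 1.

If each of some new variables is a function of at most $b$ old ones, then a level-$t$ pseudo-distribution on the old variables induces one of level $\lfloor t/b\rfloor$ on the new ones.

### 4.2 Correlation

Random variables $X,Y$ are *$\lambda$-independent* if
$$|\mathrm{Cov}(\phi(X),\psi(Y))|\le\lambda\sqrt{\mathrm{Var}\,\phi(X)\;\mathrm{Var}\,\psi(Y)}$$
for all real functions $\phi,\psi$. Equivalently, $\mathrm{Var}(\mathbb E[\psi(Y)\mid X])\le\lambda^2\,\mathrm{Var}\,\psi(Y)$ for all $\psi$. They are $\lambda$-independent *given $W$* if this holds conditioned on each value of $W$.

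### 4.3 Lipschitz Functions on Tori

Write $\|t\|$ for the distance from $t\in\mathbb T$ to $0$. Give $\mathbb T^N$ the sup metric and the uniform measure.

**Theorem 4.1 ([Aus16, Theorem 1.1]).** *For all $L,\delta>0$ there is $K=K(L,\delta)\geq1$ with the following property. For every $N$ and every $L$-Lipschitz $g:\mathbb T^N\to[0,1]$, some $\tilde g:\mathbb T^N\to[0,1]$ depending on at most $K$ coordinates has $\mathbb E(g-\tilde g)^2\le\mathbb E|g-\tilde g|\le\delta$.*

Let $E_Sg$ be the result of averaging $g$ over the coordinates in $S$. The *influence* of coordinate $c$ is $w_c(g)=\|g-E_{\{c\}}g\|_2$. For $L$-Lipschitz $g$,
$$\|g-E_Sg\|_2^2\le\sum_{c\in S}w_c(g)^2,\qquad \sum_c w_c(g)^2\le L^2. \tag{1}$$
The first bound is the Efron–Stein inequality. The second follows from the Poincaré inequality on $\mathbb T$, since $\sum_c|\partial_cg|\le L$ almost everywhere.

## 5 Mixing Games

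**Definition 5.1.** Consider a finite set of variables, each valued in a finite-dimensional vector space over $\mathbb F_p$. An *$r$-consistent affine system* assigns to each set $Z$ of at most $r$ variables a nonempty affine space $\mathrm{Sol}(Z)$ of assignments to $Z$. Whenever $Z\subseteq Z'$, restriction must map $\mathrm{Sol}(Z')$ onto $\mathrm{Sol}(Z)$.

The next lemma is the standard argument of [Gri01, Sch08].

**Lemma 5.2.** *The uniform distributions on the spaces $\mathrm{Sol}(Z)$ form a pseudo-distribution of level $t=\lfloor r/3\rfloor$.*

*Proof.* Surjective affine maps preserve uniform distributions, so the marginals are consistent. Put $\chi(y)=e^{2\pi iy/p}$ and write $P=\sum_\phi c_\phi\chi(\phi)$, where $\phi$ ranges over linear forms in at most $t$ variables.

Say $\phi\sim\psi$ if $\phi-\psi$ is constant on $\mathrm{Sol}(Z)$ for a set $Z$ containing the variables of both. By consistency the choice of $Z$ does not matter. Since $3t\le r$, this is an equivalence relation. If $\phi\not\sim\psi$ then $\tilde{\mathbb E}\chi(\phi-\psi)=0$. Let $y_\phi$ be the constant difference between $\phi$ and a fixed representative of its class. Then
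$$\tilde{\mathbb E}[P^2]=\sum_{\text{classes}}\Big|\sum_{\phi\in\text{class}}c_\phi\chi(y_\phi)\Big|^2\ge0.\qquad\square$$

**Definition 5.3.** An *$(m,\lambda,\sigma)$-mixing game* over such a system consists of jointly distributed finite-valued *questions* $z_0,\dots,z_m$. Each possible question $z$ has a set of variables $N(z)$, its *view*, and $N(z_0)\subseteq N(z_j)$ always holds. We require:

1. **Mixing.** For $1\le j<m$, the variables $z_j$ and $(z_{j+1},\dots,z_m)$ are $\lambda$-independent given $(z_0,\dots,z_{j-1})$.
2. **Soundness.** For each $j\geq1$ and all functions $Y(z_1,\dots,z_m)\in\mathrm{Sol}(N(z_j))$ and $c(z_0)\in\mathrm{Sol}(N(z_0))$,
$$\Pr\big[Y|_{N(z_0)}=c\big]\le\sigma.$$

**Definition 5.4.** A family of such games is *explicit and linear* if, in each game, the tuple $(N(z_1),\dots,N(z_m))$ is a uniformly random entry of a list of length $M$, where $M\to\infty$, and:

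1. The consistency is $r=\Omega(M)$, and the views and alphabets have size $O(1)$.
2. The list, and each space $\mathrm{Sol}(Z)$, can be computed in time $\mathrm{poly}(M)$.
3. Each entry is independent of all but $O(1)$ entries. Here two entries, whose views have unions $Z$ and $Z'$, are *independent* if $Z\cap Z'=\emptyset$ and $\mathrm{Sol}(Z\cup Z')=\mathrm{Sol}(Z)\times\mathrm{Sol}(Z')$.

**Theorem 5.5.** *For all $m\geq1$ and $\lambda,\sigma\in(0,1)$ there is an explicit and linear family of $(m,\lambda,\sigma)$-mixing games.*

We prove this in Section 8.

## 6 From Games to Graphs

Fix a mixing game. Let $b$ bound $|N(z_1)\cup\dots\cup N(z_m)|$, and assume $r\ge3b$. A *local function* is a map $f:\mathrm{Sol}(Z)\to\mathbb T$ with $|Z|\le b$. For local functions $f,g$ on $Z,Z'$, put
$$\mathrm{dist}(f,g)=\max_{x\in\mathrm{Sol}(Z\cup Z')}\|f(x|_Z)-g(x|_{Z'})\|.$$
By consistency this is a pseudometric, and viewing $f$ as a function on a larger set of variables moves it by distance $0$.

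**A random local function.** Fix integers $h,R\geq1$. For each view $N$, number the elements of $\mathrm{Sol}(N)$ by distinct elements of a fixed set $[s]$. Sample the following independently:

- the questions $(z_0,\dots,z_m)$;
- coefficients $a_1,\dots,a_m\in\{0,\dots,h\}$, with $\Pr[a_j=i]$ proportional to $R^{-i}$;
- uniformly random tables $\xi_1,\dots,\xi_m\in[0,1)^s$.

Then set
$$f^a(x)=\sum_{j=1}^m\frac{a_j}{h}\,\xi_j\big(x|_{N(z_j)}\big)\pmod 1.$$
Layer $j$ is *dead* if $a_j=0$ and *full* if $a_j=h$.

**Theorem 6.1.** *For all $L\ge1$ and $\delta\in(0,1)$ there are $h,R,m,\lambda,\sigma$ with the following property. In every $(m,\lambda,\sigma)$-mixing game with $r\ge 3b$, every $L$-Lipschitz map $A$ from local functions to $[0,1]$ satisfies*
$$\mathbb E\big(A(f^a+t)-A(f^a)\big)^2\le\delta\qquad\text{for all }t\in\mathbb T.$$

*Proof.* Choose, in this order,
$$\delta_0=\frac{\delta}{25},\quad K=K(L,\delta_0),\quad\gamma=\sqrt{\frac{\delta_0}{K}},\quad B=\frac{4L^2}{\gamma^2},\quad h=\Big\lceil\frac{2L}{\gamma}\Big\rceil,\quad R=\Big\lceil\frac B{\delta_0}\Big\rceil.$$
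Take $m$ so large that some layer is full with probability at least $1-\delta_0$. Finally put
$$\Lambda=\frac{2m^2B}{\delta_0},\qquad\lambda=\frac{\delta_0e^{-\Lambda}}{mB},\qquad\sigma=\frac{\delta_0e^{-\Lambda}}{KB}.$$

**Influential answers.** Regard $\theta\in\mathbb T^{\mathrm{Sol}(N(z_0))}$ as a local function, and define
$$g^a(\theta)=A(f^a+\theta),\qquad\mathcal H^a=\{c\in\mathrm{Sol}(N(z_0)):w_c(g^a)\ge\gamma/2\}.$$
The function $g^a$ is $L$-Lipschitz, so $|\mathcal H^a|\le B$ by (1). For fixed $a$, the set $\mathcal H^a$ depends only on $z_0$ and on the questions and tables of the layers that are not dead.

**Pivots.** For fixed $a$ and $0\le i\le m$, let
$$D_i^a(c)=\Pr\big[c\in\mathcal H^a\mid z_0,\dots,z_i,\ \xi_1,\dots,\xi_i\big].$$
Then $\sum_cD_i^a(c)\le B$, and $D_m^a(c)=1$ for $c\in\mathcal H^a$. Choose an independent threshold $\tau$ with $\ln\tau$ uniform in $[-\Lambda,0]$. The *pivot* of $c\in\mathcal H^a$ is
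$$\pi^a(c)=\min\{i:D_i^a(c)\ge\tau\}.$$

**Claim 6.2.** *For any fixed $a,a'$,*
$$\mathbb E\,\#\{c\in\mathcal H^a\cap\mathcal H^{a'}:\pi^a(c)\ne\pi^{a'}(c)\}\le2mB/\Lambda.$$

*Proof.* If the pivots differ, then $\tau$ lies between $D_i^a(c)$ and $D_i^{a'}(c)$ for some $i<m$. For a given $i$, the probability of this over $\tau$ is at most
$$\frac1\Lambda\left|\ln\frac{D_i^{a'}(c)}{D_i^a(c)}\right|\le\frac1\Lambda\left(\frac{D_i^{a'}(c)}{D_i^a(c)}+\frac{D_i^a(c)}{D_i^{a'}(c)}\right).$$
Conditioning on $z_0,\dots,z_i,\xi_1,\dots,\xi_i$ gives
$$\mathbb E\sum_{c\in\mathcal H^a}\frac{D_i^{a'}(c)}{D_i^a(c)}\le\mathbb E\sum_cD_i^{a'}(c)\le B.$$
The same holds with $a$ and $a'$ exchanged. Sum over $i$. $\square$

**Claim 6.3.** *For fixed $a$ with $a_j=0$, we have $\mathbb E\,\#\{c\in\mathcal H^a:\pi^a(c)=j\}\le e^\Lambda\lambda B$.*

*Proof.* Condition on $z_0,\dots,z_{j-1}$ and $\xi_1,\dots,\xi_{j-1}$. Average the indicator of $c\in\mathcal H^a$ over the tables after layer $j$. Since layer $j$ is dead, the result is a $[0,1]$-valued function $\phi_c(z_{j+1},\dots,z_m)$.

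Now $D_j^a(c)=\mathbb E[\phi_c\mid z_j]$ and $D_{j-1}^a(c)=\mathbb E\phi_c$. By mixing (or trivially, if $j=m$),
$$\mathbb E\sum_c\big(D_j^a(c)-D_{j-1}^a(c)\big)^2\le\lambda^2\,\mathbb E\sum_c\phi_c^2\le\lambda^2B.$$
The pivot is $j$ only if $D_{j-1}^a(c)<\tau\le D_j^a(c)$, and $\tau$ has density at most $e^\Lambda$. By Cauchy–Schwarz, the expected count is at most
$$e^\Lambda\,\mathbb E\sum_{c\in\mathcal H^a}|D_j^a(c)-D_{j-1}^a(c)|\le e^\Lambda\sqrt B\sqrt{\lambda^2B}.\qquad\square$$

**Claim 6.4.** *For random $a$, we have $\mathbb E\,\#\{c:w_c(g^a)\ge\gamma,\ \pi^a(c)\ge1\}\le3\delta_0$.*

*Proof.* By Claim 6.3, pivots at dead layers contribute at most $me^\Lambda\lambda B=\delta_0$.

Suppose $a_j>0$, and let $a'=a-e_j$ be obtained by lowering $a_j$ by one. Then $|g^a-g^{a'}|\le L/h\le\gamma/2$ pointwise. Hence $w_c(g^a)\ge\gamma$ implies $c\in\mathcal H^a\cap\mathcal H^{a'}$. Also $\Pr[a]=\Pr[a']/R$. By Claim 6.2, the remaining pivots contribute at most
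$$\frac{2m^2B}\Lambda+\frac1R\sum_{a'}\Pr[a']\sum_{j=1}^m\mathbb E\,\#\{c\in\mathcal H^{a'}:\pi^{a'}(c)=j\}\le\delta_0+\frac BR\le2\delta_0.$$
The middle step uses that each $c\in\mathcal H^{a'}$ has exactly one pivot. $\square$

**Using a full layer.** Fix $a$ with a full layer, and let $j$ be the first one. Given $z_1,\dots,z_m$ and the other tables, $A(f^a)$ is an $L$-Lipschitz function $F(\xi_j)$ on $\mathbb T^{\mathrm{Sol}(N(z_j))}$. Theorem 4.1 gives $\tilde F$ depending on a set $J$ of at most $K$ coordinates, with $\mathbb E(F-\tilde F)^2\le\delta_0$. Take the first such $J$ in a fixed order. It is chosen without reference to $z_0$ or $\xi_j$.

Let $\mathrm{res}:\mathrm{Sol}(N(z_j))\to\mathrm{Sol}(N(z_0))$ be restriction, and put $S=\mathrm{res}(J)$.

An answer with pivot $0$ lies in the list $\{c:D_0^a(c)\ge e^{-\Lambda}\}$. This list depends only on $z_0$ and has size at most $Be^\Lambda$. By soundness and a union bound over positions in $J$ and in the list, $S$ meets the list with probability at most $KBe^\Lambda\sigma=\delta_0$.

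Now let $a$ be random. Let $\mathcal E$ be the event that some layer is full and some $c\in S$ has $w_c(g^a)\ge\gamma$. Together with Claim 6.4, we have shown $\Pr[\mathcal E]\le4\delta_0$.

When layer $j$ is full, $g^a(\theta)=F(\xi_j+\theta\circ\mathrm{res})$. The function $\tilde g(\theta)=\tilde F(\xi_j+\theta\circ\mathrm{res})$ depends only on the coordinates in $S$, so $E_S\tilde g$ is constant. By (1),
$$\mathrm{Var}(g^a)=\mathrm{Var}(E_Sg^a)+\|g^a-E_Sg^a\|_2^2\le\|g^a-\tilde g\|_2^2+K\gamma^2+\mathbf 1_{\mathcal E}.$$

For each fixed $\theta$, the table $\xi_j+\theta\circ\mathrm{res}$ is again uniform. This has two consequences. First, $\mathbb E_{\xi_j}\|g^a-\tilde g\|_2^2\le\delta_0$. Second,
$$\mathbb E_{\xi_j}\big(A(f^a+t)-A(f^a)\big)^2=\mathbb E_{\xi_j,\theta}\big(g^a(\theta+t)-g^a(\theta)\big)^2\le4\,\mathbb E_{\xi_j}\mathrm{Var}(g^a).$$
Adding the probability that no layer is full, the quantity in the theorem is at most $\delta_0+4(\delta_0+\delta_0+4\delta_0)=\delta$. $\square$

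*Proof of Theorem 1.1.* Assume $\varepsilon\le1/3$, and put $\eta=\min\{1/(4k+2),1/20\}$. Apply Theorem 6.1 with $L=1/\eta$ and $\delta=\varepsilon/8$, and take a large game from Theorem 5.5.

**The graph.** Round every table entry down to a multiple of $1/\lceil4m/\eta\rceil$. This moves $f^a$ by at most $\eta/4$. For each entry of the list of views, each $a$, and each tuple of rounded tables, create $\prod_jR^{h-a_j}$ vertices. Each such vertex $v$ carries the resulting local function $f_v$. Thus a uniformly random vertex carries the rounded version of $f^a$. Join $u$ and $v$ when
$$\mathrm{dist}(f_u,f_v+1/2)\le\eta.$$
This graph has no loops, has $n=\Theta(M)$ vertices, and is computable in polynomial time.

**Soundness.** Let $I$ be a nonempty independent set, and define
$$A(f)=\max\Big\{0,\ 1-\frac1\eta\min_{u\in I}\mathrm{dist}(f,f_u)\Big\}.$$
For $v\in I$ we have $A(f_v)=1$ and $A(f_v+1/2)=0$. So $A(f^a)-A(f^a+1/2)\ge1/2$ with probability at least $|I|/n$. Theorem 6.1 gives $|I|/n\le4\delta=\varepsilon/2$.

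**Completeness.** Given an assignment $x$, color $v$ by $\lfloor(2k+1)f_v(x)\rfloor\in\mathbb Z_{2k+1}$. By Lemma 5.2 this defines a pseudo-distribution on colorings of level $\Omega(r/b)=\Omega(n)$.

On an edge $uv$, every local solution has $(2k+1)(f_u(x)-f_v(x))\in[k,k+1]$ modulo $2k+1$. The two colors therefore differ by $\pm k$. The graph on $\mathbb Z_{2k+1}$ with differences $\pm k$ is $C_{2k+1}$.

**Bounded degree.** Call $v$ *flat* if all values of $f_v$ lie within $\eta$ of a single point $t_v$. If adjacent vertices come from independent entries, both are flat. So the vertices that are not flat have bounded degree.

Adjacent flat vertices satisfy $\|t_u-t_v\|\ge1/2-3\eta>1/3$. The flat vertices are thus 3-colorable, and by soundness there are at most $3\varepsilon n/2\le n/2$ of them. Deleting them preserves completeness and leaves independence ratio at most $\varepsilon$. $\square$

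*Proof of Corollary 1.2.* Item 1 is the case $k=1$. For item 2, pull back a maximum independent set of $C_{2k+1}$. For some rotation of the cycle, its pseudo-expected size is at least $kn/(2k+1)$.

For item 3, use the vertices and functions above, with $\eta<\min\{1/(2\ell),\varepsilon/3\}$ and $\delta=\varepsilon/(4\ell)$. Make $\{v_0,\dots,v_{\ell-1}\}$ a hyperedge when $\mathrm{dist}(f_{v_i},f_{v_0}+i/\ell)\le\eta$ for all $i$.

If $I$ contains no hyperedge, then each $v\in I$ has $A(f_v+i/\ell)=0$ for some $i$. Hence $|I|/n\le4\ell\delta=\varepsilon$. On the other hand, under any local solution the values on a hyperedge meet every arc of length $1/\ell+3\eta$. For some such arc, the pseudo-expected number of vertices landing in it is at most $(1/\ell+3\eta)n$. $\square$

## 7 Preliminaries II: Constructing Mixing Games

### 7.1 Coset Complexes

Fix $d\ge3$ and a prime $q$. For $s>d$, let $\hat G\le\mathrm{SL}_d(\mathbb F_q[t]/(t^s))$ be generated by the elementary matrices $e_{i,i+1}(at+b)$, with $i\in\mathbb Z_d$ and $a,b\in\mathbb F_q$. Let $K_i$ be generated by those with index other than $i$. The complex $X$ has the cosets $gK_i$ as its vertices of *type* $i$, and the tuples $(gK_1,\dots,gK_d)$ as its *chambers*.

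**Theorem 7.1 ([KO18]; see also [HS22]).** *The groups $K_i$ are distinct $q$-groups of equal order, and their matrix entries have degree less than $d$. In the link of every face with at most $d-2$ vertices, including the empty face, the random walk has second eigenvalue at most $\lambda_0=O_d(q^{-1/2})$.*

Let $G\trianglelefteq\hat G$ consist of the matrices congruent to the identity modulo $t^d$. It is a $q$-group of index at most $q^{d^3}$, and it meets each $K_i$ trivially. So $G$ acts freely on the vertices of $X$, preserving types. As $s\to\infty$, the order of $G$ tends to infinity, $X$ is computable in time $\mathrm{poly}(|G|)$, and each vertex lies in $O(1)$ chambers.

For $i\ne j$, the vertices of types $i$ and $j$ in a uniformly random chamber form a uniformly random edge of a regular bipartite graph $H_{\{i,j\}}$. Its degree is $[K_i:K_i\cap K_j]\ge q$.

Let $\omega=(u_1,\dots,u_d,v_1,\dots,v_d)$ be a pair of independent uniformly random chambers. The next lemma is standard (compare [DD19]).

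**Lemma 7.2.** *For disjoint sets $I,I',I''$ of the $2d$ coordinates, $\omega_I$ and $\omega_{I'}$ are $d^3\lambda_0$-independent given $\omega_{I''}$.*

*Proof.* First take single coordinates. The two chambers remain independent after conditioning, so assume both coordinates lie in one link, which has $d'$ types. Take a mean-zero, unit-variance function on each of the two types, and extend by zero to the other types. The Rayleigh quotient of the result is their covariance divided by $d'-1$. So the two coordinates are $d\lambda_0$-independent.

For larger sets, use
$$\mathrm{Cov}(\phi,\psi)=\mathrm{Cov}(\phi,\mathbb E[\psi\mid\omega_i])+\mathbb E\,\mathrm{Cov}(\phi,\psi\mid\omega_i),$$
where $i$ is a coordinate of $\psi$. Induction gives the bound $|I||I'|d\lambda_0\le d^3\lambda_0$. $\square$

**Lemma 7.3.** *Let $X_1,X_2$ be $\lambda$-independent given $W$, and suppose $F_1(X_1,W)=F_2(X_2,W)$ with probability at least $1-\zeta$. Then $F_1$ equals its most likely value given $W$ with probability at least $1-\zeta-\lambda$.*

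*Proof.* Given $W$, let $p_1,p_2$ be the laws of $F_1,F_2$. They agree with probability at most
$$\sum_c\Big(p_1(c)p_2(c)+\lambda\sqrt{p_1(c)p_2(c)}\Big)\le\max_cp_1(c)+\lambda.\qquad\square$$

### 7.2 Product-Expanding Codes

For codes $C_A,C_B\subseteq\mathbb F_p^\Delta$, the tensor code $C_A\otimes C_B$ consists of the matrices with columns in $C_A$ and rows in $C_B$. The pair is *$\rho$-product-expanding* if every $c\in C_A\otimes\mathbb F_p^\Delta+\mathbb F_p^\Delta\otimes C_B$ is a sum of at most $|c|/(\rho\Delta)$ single columns from $C_A$ and single rows from $C_B$, placed on distinct lines. Here $|c|$ is the Hamming weight.

**Theorem 7.4 ([KP22, Theorem 1]).** *For each prime $p$ there is $\rho\in(0,1)$ such that, for all large $\Delta$, there are codes $C_A,C_B\subseteq\mathbb F_p^\Delta$ of dimensions $\lceil0.9\Delta\rceil$ and $\lfloor0.1\Delta\rfloor$ with the following properties. Both $(C_A,C_B)$ and $(C_A^\perp,C_B^\perp)$ are $\rho$-product-expanding, and all four codes have distance at least $\rho\Delta$.*

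The cited theorem gives product expansion with high probability for a random pair, hence also for its dual pair. The distance bound holds for random codes as well. Our $\Delta$ is constant, so we find the codes by exhaustive search.

## 8 Constructing Mixing Games

### 8.1 An Affine Tanner System

Fix a prime $p$, take $\rho$ from Theorem 7.4, and in this section set $\eta=\rho^2/20$. Let $H=(V_0,V_1,E)$ be a $\Delta$-regular bipartite graph with $W$ vertices on each side. Assume:

- $\Delta\ge2/\eta$, and $\Delta$ is large enough for Theorem 7.4;
- the endpoints of a random edge are $(\rho^2/100)$-independent;
- a group $G$ with $p\nmid|G|$ acts on $H$, preserving the sides and acting freely on vertices.

By the expander mixing lemma,
$$\text{every set $T$ of at most $\eta W/2$ vertices spans at most $\eta\Delta|T|/4$ edges.} \tag{2}$$

Number the edges $E(u)$ at each vertex $u$ by $[\Delta]$, in a $G$-invariant way. The Tanner code
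$$\mathcal T=\{y\in\mathbb F_p^E:y|_{E(u)}\in C_A\text{ for all }u\}$$
is $G$-invariant and has dimension at least $0.8|E|$. Take any projection onto $\mathcal T$ and average its conjugates under $G$. This gives a matrix $\Pi\in\mathbb F_p^{E\times E}$ with
$$\Pi(ge,gf)=\Pi(e,f),\qquad\text{all columns in }\mathcal T,\qquad\mathrm{rank}\,\Pi\ge0.8|E|.$$

The square complex $H\times H$ has vertices $(u,v)$, edges $(e,v)$ and $(u,f)$, and squares $(e,f)$. The group $G$ acts on it diagonally. The squares at $w=(u,v)$ form a $\Delta\times\Delta$ array $E(u)\times E(v)$. Each of the $2\Delta$ neighbors of $w$ shares one row or one column of this array. Define
$$\mathcal C_w=b_w+C_A\otimes C_B,\qquad b_w=\begin{cases}0&v\in V_0,\\ \Pi|_{E(u)\times E(v)}&v\in V_1.\end{cases}$$

Adjacent vertices constrain their shared line to the *same coset*. For a shared row they have the same $v$, and hence the same shift. For a shared column both cosets equal $C_A$, because the columns of $\Pi$ lie in $\mathcal T$.

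An *assignment* chooses $x_w\in\mathcal C_w$ for each vertex $w$. It *satisfies* an edge if the two endpoints agree on their shared line.

### 8.2 Local Consistency

In this subsection all vertex sets and assignments are $G$-invariant, and the variables are the $G$-orbits of vertices. A *solution* on $S$ is an assignment to $S$ in which any two corners of a square that both lie in $S$ agree on that square. Solutions form an affine space. Call $S$ *$t$-closed* if every vertex outside $S$ has at most $t\Delta$ neighbors in $S$.

**Lemma 8.1.** *If $S$ is $2\eta$-closed and $w\notin S$, every solution on $S$ extends to $S\cup Gw$.*

*Proof.* Let $Q$ be the set of squares at $w$ that have a corner in $S$. The solution prescribes values $y$ on $Q$. Call a line at $w$ *known* if the neighbor sharing it is in $S$. There are at most $2\eta\Delta$ known lines.

An unknown line has at most $4\eta\Delta$ entries in $Q$. Indeed, at most $2\eta\Delta$ come from known lines crossing it. The others come from neighbors in $S$ of the vertex sharing the line, and that vertex lies outside $S$. It follows that $|Q|\le6\eta\Delta^2$.

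We must extend $y-b_w$ from $Q$ to a word of $C_A\otimes C_B$. This is possible if $y-b_w$ is orthogonal to every dual codeword $c$ supported on $Q$. By product expansion of the dual pair, $c$ is a sum of at most $6\eta\Delta/\rho=0.3\rho\Delta$ nonzero columns from $C_A^\perp$ and rows from $C_B^\perp$. Each has weight at least $\rho\Delta$. So $c$ has at least $0.7\rho\Delta>4\eta\Delta$ nonzero entries on each line used, and all these lines are known.

On a known line, $y-b_w$ lies in $C_A$ or $C_B$, by the same-coset property. This proves orthogonality. Finally, copy the extension to the orbit $Gw$. No two vertices of an orbit share a square, so this creates no conflict. $\square$

An intersection of $\eta$-closed sets is $\eta$-closed. Let $\mathrm{cl}(Z)$ be the smallest $\eta$-closed set containing $Z$. Let $\mathrm{Sol}(Z)$ consist of the restrictions to $Z$ of solutions on $\mathrm{cl}(Z)$.

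**Lemma 8.2.** *This is an $r$-consistent affine system for $r=\lfloor\eta|G|/4\rfloor$. Moreover, suppose $Z,Z'$ each have at most $b\le r/2$ orbits and are at distance at least $2b+3$. Then $\mathrm{Sol}(Z\cup Z')=\mathrm{Sol}(Z)\times\mathrm{Sol}(Z')$.*

*Proof.* By freeness, $|G|\le W$, and an orbit meets each copy $H\times\{v\}$ or $\{u\}\times H$ at most once. Apply (2) in each copy. This shows that every set of at most $2r$ orbits induces average degree at most $\eta\Delta$.

To compute $\mathrm{cl}(Z)$, repeatedly add an orbit whose vertices have more than $\eta\Delta$ neighbors in the current set. If $Z$ has $i$ orbits, with $1\le i\le r$, then $i$ additions would produce $2i$ orbits with average degree above $\eta\Delta$. So fewer than $i$ orbits are added.

Let $Z\subseteq Z'$, where $Z'$ has at most $r$ orbits. By the degree bound, we can order the orbits of $\mathrm{cl}(Z')\setminus\mathrm{cl}(Z)$ so that each of their vertices has at most $\eta\Delta$ neighbors in earlier orbits of this set. Add them to $\mathrm{cl}(Z)$ in this order.

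Every intermediate set is $2\eta$-closed. A vertex outside $\mathrm{cl}(Z')$ has at most $\eta\Delta$ neighbors in it. A vertex still to be added has at most $\eta\Delta$ neighbors in $\mathrm{cl}(Z)$, and at most $\eta\Delta$ among the added orbits. By Lemma 8.1, every solution on $\mathrm{cl}(Z)$ extends to $\mathrm{cl}(Z')$. This gives consistency, and the case $Z=\emptyset$ gives nonemptiness.

For the last statement, each closure lies within distance $b$ of its set. The two closures are then at distance at least 3. So their union is $\eta$-closed, and no square meets both. $\square$

### 8.3 A Gap Independent of the Degree

From now on, assignments need not be $G$-invariant.

**Lemma 8.3.** *There is $\gamma_0>0$, depending only on $p$, such that every assignment violates more than a $\gamma_0$ fraction of the edges of $H\times H$.*

*Proof.* Put $\zeta_0=\rho^4/10^4$ and $\gamma_0=\zeta_0\eta^2/32$. Let $x$ minimize the number of violated edges, and suppose it violates at most a $\gamma_0$ fraction. We find a large product subcomplex on which $x$ is exact, and then bound the rank of $\Pi$.

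**Pruning.** Call an edge $e$ of the first factor *bad* if $(e,v)$ is violated for more than a $\zeta_0$ fraction of the vertices $v$. At most an $\eta^2/16$ fraction of the edges are bad. Delete them. Then repeatedly delete any vertex that has lost more than $\eta\Delta$ edges, together with its remaining edges.

Let $T$ be the set of deleted vertices. As long as $|T|\le\eta W/2$, (2) gives
$$\eta\Delta|T|\le2\cdot\frac{\eta^2}{16}\Delta W+\frac{\eta\Delta|T|}4,$$
so $|T|\le\eta W/6$. Since $\eta W\ge2$, the process stops before $|T|$ reaches $\lceil\eta W/4\rceil$. Thus the surviving edge set $E_1$ has density at least $1-\eta$, and each surviving vertex keeps at least $(1-\eta)\Delta$ edges.

Prune the second factor in the same way to get $E_2$. A cell of $H\times H$ *survives* if both of its coordinates do.

**No surviving edge is violated.** Let $\mathcal B$ be the set of surviving violated edges, and let $\beta$ be its density among all edges. Let $\alpha(w)$ be the fraction of the edges at $w$ that lie in $\mathcal B$. For an edge of $H\times H$, let $\phi$ be the fraction of its $\Delta$ squares whose opposite edge lies in $\mathcal B$.

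In each parallel class, such as $\{(e,v)\}_v$, the set $\mathcal B$ has density at most $\zeta_0$. On this class, $\phi$ is obtained by applying the random walk operator of $H$ to the indicator of $\mathcal B$. Separating the eigenvalues $\pm1$ from the rest gives
$$\mathbb E\phi^2\le(2\zeta_0+\rho^4/10^4)\beta=3\zeta_0\beta. \tag{3}$$

Consider an edge of $\mathcal B$ with endpoints $w,w'$. By the distance of the codes, $x_w$ and $x_{w'}$ differ on at least $\rho\Delta$ of its squares. All but $\eta\Delta$ of these squares survive, and each contains another violated edge. Therefore
$$\rho\le\eta+2\alpha(w)+2\alpha(w')+\phi. \tag{4}$$

Now consider a surviving vertex $w$. Let $M_{\rm row}$ and $M_{\rm col}$ be the matrices assembled from the rows and the columns, respectively, that the neighbors of $w$ assign. Then $M_{\rm row}-b_w$ has rows in $C_B$, and $M_{\rm col}-b_w$ has columns in $C_A$.

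Apply product expansion to $M_{\rm row}-M_{\rm col}$. It shows that changing at most $|M_{\rm row}-M_{\rm col}|/(\rho\Delta)$ of these lines makes both matrices equal to one element of $\mathcal C_w$. By minimality of $x$, at most that many edges at $w$ are violated. The two matrices can differ on a square only if one of its two edges away from $w$ is violated. At most $2\eta\Delta^2$ squares at $w$ fail to survive. Hence
$$\rho\,\alpha(w)\le\eta+\bar\phi(w), \tag{5}$$
where $\bar\phi(w)$ is the average of $\phi$ over the edges at $w$.

Call $w$ *heavy* if $\alpha(w)\ge\rho/8$. By (5), heavy vertices have $\bar\phi\ge\rho^2/16$, so their density is at most $256\,\mathbb E\phi^2/\rho^4$. By (4), each edge of $\mathcal B$ has a heavy endpoint or has $\phi\ge\rho/4$. With (3),
$$\beta\le\Big(\frac{512}{\rho^4}+\frac{16}{\rho^2}\Big)3\zeta_0\beta\le\frac\beta2.$$
So $\beta=0$.

**The rank bound.** The four corners of each square in $E_1\times E_2$ now agree on a value. These values form a matrix $y$.

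Look at the corners with $v\in V_0$. They show that each row of $y$ is, on each block $E(v)\cap E_2$ with $v\in V_0$, the restriction of a word of $C_B$. So $\mathrm{rank}\,y\le W\dim C_B\le0.1|E|$. The corners with $v\in V_1$ give the same bound for $y-\Pi|_{E_1\times E_2}$. Therefore $\mathrm{rank}\,\Pi\le(0.2+2\eta)|E|<0.8|E|$, a contradiction. $\square$

### 8.4 The Game

*Proof of Theorem 5.5.* Choose a prime $p>4/\sigma$, and take $\gamma_0$ from Lemma 8.3. Choose an integer $T$ large and $\lambda'\le\min\{\lambda,\rho^2/100\}$ small, so that
$$\zeta:=\frac{720}{\sigma^2}\Big(\sqrt{2/T}+\lambda'\Big)\quad\text{satisfies}\quad\zeta':=2\zeta+\lambda'<\min\Big\{\frac\sigma2,\frac{\gamma_0}5\Big\}.$$
Put $D=4^T$ and $d=D+m$. Take the complexes of Section 7.1 for a prime $q\ne p$. Choose $q$ so large that $d^3\lambda_0\le\lambda'$ and each graph $H_{\{i,j\}}$ meets the assumptions of Section 8.1.

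**Construction.** For each pair $P\subseteq[D]$, build the system of Section 8.1 on $H_P\times H_P$, using separate variables for different pairs. Let $\mathrm{Sol}$ be the product of these systems. By Lemma 8.2 it is $\Omega(|G|)$-consistent.

Sample a pair of chambers $\omega$ and set
$$z_0=(u_i,v_i)_{i\le D},\qquad z_j=(u_{D+j},v_{D+j})\quad(1\le j\le m).$$
For each $P$, the question $z_0$ determines a uniformly random square of $H_P\times H_P$, with corners $(u_i,v_{i'})$ for $i,i'\in P$. Let $N(z_0)$ consist of the orbits of all these corners.

For $j\ge1$, let $N(z_j)$ consist, for all $P$, of the orbits of the vertices $(u,v)$ of $H_P\times H_P$ such that $u$ shares a chamber with $u_{D+j}$ and $v$ shares a chamber with $v_{D+j}$. Then $N(z_0)\subseteq N(z_j)$, and mixing follows from Lemma 7.2.

The views depend only on the $G$-orbit of $\omega$. There are $M=\Theta(|G|)$ such orbits, all of the same size, and they form our list. Views have bounded size, and each variable occurs in boundedly many entries. Closures and solution spaces are computable in polynomial time. Together with the last part of Lemma 8.2, this verifies Definition 5.4.

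It remains to prove soundness. Suppose that $Y$ and $c$ win with probability greater than $\sigma$.

**Finding a stable scale.** Let $I$ be a set of coordinates of $z_0$. Let $Y_I$ list the values of $Y$ at those corners whose two coordinates both lie in $I$, indexed by $P$ and the types of the corner. It is a function of $\omega_I$ and $(z_1,\dots,z_m)$.

Let $\nu_I$ be the law of $Y_I$ given $z_0$, and let $\mu_I$ be its law given only $\omega_I$. Apply Lemma 7.2, given $\omega_I$, to the indicator of each value of $Y_I$. Summing over the values gives
$$\mathbb E\|\nu_I-\mu_I\|_2^2\le\lambda'^2. \tag{6}$$

The collision probability $\kappa(I)=\mathbb E\|\nu_I\|_2^2$ lies in $[0,1]$ and is nonincreasing in $I$. Identify a set of types with its coordinates in both chambers, and let $\kappa_t$ be the average of $\kappa$ over the $t$-subsets of $[D]$. For some $t\in\{1,4,\dots,4^{T-1}\}$ we have $\kappa_t-\kappa_{4t}\le1/T$.

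By averaging, there is a set $U$ of $4t$ types containing disjoint sets $S,S',P$ of sizes $t,t,2$ such that
$$\kappa(S)-\kappa(U)\le2/T,\qquad\kappa(S')-\kappa(U)\le2/T.$$
Identify each corner $w$ of the square for $P$ with its two coordinates. Let $\mathcal I$ consist of $S$, $S'$, and the sets $S\cup w$ and $S'\cup w$ for the four corners. By monotonicity, each of these ten sets $I$ has $\kappa(I)-\kappa(U)\le2/T$.

**Matching the lists.** For $I\in\mathcal I$, put
$$e_I=\sqrt{\|\nu_I\|_2^2-\|\nu_U\|_2^2}+\|\nu_I-\mu_I\|_2.$$
By (6), $\mathbb Ee_I\le\sqrt{2/T}+\lambda'$. For a possible value $y$ of $Y_I$, let $\hat y$ be an extension of largest $\nu_U$-mass. Then
$$\|\nu_I\|_2^2-\|\nu_U\|_2^2\ge\sum_y\nu_I(y)\big(\nu_I(y)-\nu_U(\hat y)\big)\ge\max_y\big(\nu_I(y)-\nu_U(\hat y)\big)^2.$$
So $|\mu_I(y)-\nu_U(\hat y)|\le e_I$, and every other extension of $y$ has $\nu_U$-mass at most $e_I$.

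Choose $\vartheta$ uniformly from $[\sigma/4,\sigma/2]$, and call an atom *popular* if its mass is at least $\vartheta$. By the previous paragraph, restriction is a bijection from the popular atoms of $\nu_U$ to those of $\mu_I$, unless one of the following happens:

- $e_I\ge\sigma/8$;
- $\vartheta$ is within $e_I$ of the mass of one of the at most $8/\sigma$ atoms of $\nu_U$ that have mass at least $\sigma/8$.

These events have total probability at most $(8/\sigma+64/\sigma^2)\,\mathbb Ee_I\le\zeta/10$. Fix $\vartheta$ so that all ten bijections hold with probability at least $1-\zeta$ over $z_0$.

**The lists are nonempty.** With probability at least $1-\zeta$, the laws $\mu_S$, $\mu_{S'}$ and $\nu_U$ agree on whether they have a popular atom. The first two depend only on $\omega_S$ and $\omega_{S'}$, respectively. By Lemma 7.3, the answer for $\nu_U$ takes one fixed value with probability at least $1-\zeta'$.

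The winning strategy gives $\mathbb E\max_y\nu_U(y)\ge\sigma$. So $\nu_U$ has a popular atom with probability at least $\sigma/2>\zeta'$. It therefore has one with probability at least $1-\zeta'$.

**Averaging in $\mathbb F_p$.** Any distribution has at most $4/\sigma<p$ popular atoms. For a corner $w$, let $\bar y_w$ be the unweighted average, over $\mathbb F_p$, of the values at $w$ of the popular atoms of $\nu_U$. Set $\bar y_w=\bot$ if there are none.

Each atom of $\nu_U$ assigns to each corner $w$ an element of $\mathcal C_w$, and satisfies the four edges of the square. These conditions are affine, so the averages satisfy them too.

Form the same average from $\mu_{S\cup w}$ and from $\mu_{S'\cup w}$. When the bijections hold, both equal $\bar y_w$. By Lemma 7.2, $\omega_S$ and $\omega_{S'}$ are $\lambda'$-independent given $\omega_w$. So Lemma 7.3 gives a value $x(\omega_w)$, depending only on the vertex $\omega_w$, that equals $\bar y_w$ with probability at least $1-\zeta'$. Where $x$ is $\bot$, replace it by any element of the local affine code.

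This defines an assignment to $H_P\times H_P$. It satisfies all four edges of a uniformly random square with probability at least $1-5\zeta'>1-\gamma_0$. A random edge of a random square is uniform, so this contradicts Lemma 8.3. $\square$
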